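# The Cauchy–Born rule at positive temperature: $W^{1,\infty}$ error estimates for complex lattices with non-convex interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a multilattice in dimension $d\ge2$ in thermal equilibrium under a small body force. The interaction is many-body and non-convex; it may be frame indifferent and may contain hard constraints. At a fixed small temperature we prove that the mean strain and the mean shifts at *every* atom are given by the solution of the Cauchy–Born equations for the free energy. The error is $O(\epsilon^{1-\theta})$, where $\epsilon$ is the lattice spacing and $\theta>0$ is any prescribed number. We also bound the thermal fluctuations and estimate the error of a finite temperature quasicontinuum method. The main tool is a multiscale construction that replaces the non-convex energy by a uniformly convex one on the same lattice.

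## 1 Introduction

The Cauchy–Born rule derives nonlinear elasticity from an atomistic model. It underlies the quasicontinuum (QC) method for simple lattices [26] and for complex lattices [27]. At zero temperature its accuracy is well understood, see [15, 24, 23]. For one-dimensional complex lattices, Abdulle, Lin and Shapeev [1] analyzed the homogenized QC (HQC) method in $W^{1,\infty}$, the norm that controls each individual bond.

At positive temperature the rule is applied with the free energy in place of the stored energy, usually in a quasi-harmonic approximation [14, 29]. The exact solution is now a Gibbs measure, and the analysis of such methods has been essentially one-dimensional [5, 25]. The reason is that at a fixed temperature a positive fraction of the bonds lies outside the region where the energy is convex, and these bonds interact through elastic fields that are not summable. Non-convexity can produce phase transitions [4], yet frame indifference makes it unavoidable.

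Macroscopic limits are known for scalar models with convex potentials [17, 12], with rates of convergence [3]. There are also results for special classes of non-convex scalar potentials [11, 13, 9]. For vectorial non-convex models, Kotecký and Luckhaus [21] proved a large deviation principle, which gives no rate and no information on individual atoms. The work closest to ours is that of Adams, Buchholz, Kotecký and Müller [2]; see also [20]. For simple lattices with smooth potentials under *affine* deformation, they prove regularity and strict convexity properties of the low temperature free energy, and a Gaussian scaling limit. The source terms in that limit have the size of the thermal fluctuations and produce no macroscopic strain.

In this paper we treat loads that produce a non-uniform strain whose size is independent of $\epsilon$. We prove that the Gibbs measure is in local equilibrium with the Cauchy–Born solution at every site, with an almost first order error, uniformly in small temperature. We know of no earlier error estimate, in any norm, for such deformations of a non-convex vectorial model at fixed temperature in $d\ge2$. We do not reach the exponent $1$, and the admissible loads and temperatures depend on the loss $\theta$.

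The proof does not use the renormalization group analysis of [2], although it borrows the polymer algebra of Brydges and Yau [8]. No variable is integrated out. Instead, an isolated non-convex term is replaced by its conditional expectation in a large cube, and the typical part of the result is absorbed into a *non-Gaussian* convex Hamiltonian. Hypercontractivity shows that what is left is of second order. Several ingredients have precedents. Restoring convexity by averaging appears in [11], and conditional expectations in cubes appear in [7]. Our hypercontractive estimate combines ideas of [28] and [6]. We analyze the convex model by a two-scale expansion of a Langevin equation, as in [3], and by perturbative Calderón–Zygmund estimates.

Section 2 describes the model and the results. Section 3 constructs the convex Hamiltonian, and Section 4 studies its homogeneous states. The main results are proved in Section 5, and Section 6 gives examples.

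## 2 Method Formulation and Main Results

### 2.1 Displacements and Function Spaces

We work in lattice units. Let $d\ge2$, $\mathcal L=(\mathbb Z/N\mathbb Z)^d$ and $\epsilon=1/N$. Let $\mathcal P\ni1$ be a finite set of species. A displacement is a family $u=(u_\alpha)_{\alpha\in\mathcal P}$ of maps $\mathbb Z^d\to\mathbb R^d$. For a matrix $F$, let $\mathcal U_F$ be the set of displacements such that each $u_\alpha(x)-Fx$ is $N$-periodic, modulo addition of a constant vector. Integrals over $\mathcal U_F$ are Lebesgue integrals with $u_1(0)=0$.

Fix a finite set $\mathcal R\subset(\mathbb Z^d\times\mathcal P)\setminus\{(0,1)\}$ containing all $(e_i,1)$ and all $(0,\alpha)$ with $\alpha\neq1$. Put
$$Du(x)=\big(u_\alpha(x+r)-u_1(x)\big)_{(r,\alpha)\in\mathcal R}\in\mathcal Z:=(\mathbb R^d)^{\mathcal R},\qquad \hat F=(Fr)_{(r,\alpha)\in\mathcal R}.$$
For a field $z$ on $\mathcal L$ we use one unnormalized and one normalized norm,
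$$\|z\|^2=\sum_x|z(x)|^2,\qquad \|z\|_p^p=N^{-d}\sum_x|z(x)|^p .$$
Thus $\|z\|_\infty\le N^{d/p}\|z\|_p$. Distances between sites are measured in the maximum norm, and $B(x,r)$ is the cube of sites within distance $r$ of $x$.

### 2.2 Interaction and Thermal Equilibrium

The energy is $E(u)=\sum_{x\in\mathcal L}V(Du(x))$, where $V:\mathcal Z\to\mathbb R\cup\{+\infty\}$ is a Borel function. Let $f\in C^{1/2}(\mathbb T^d;\mathbb R^d)$ have mean zero on the unit torus. The atomic force $f^\epsilon(x)$ is $\epsilon$ times the average of $f$ over $\epsilon(x+[-\frac12,\frac12]^d)$. At temperature $T=1/\beta$, the Gibbs measure on $\mathcal U_F$ has density proportional to
$$\exp\Big(-\beta\Big[E(u)-\sum_x f^\epsilon(x)\cdot u_1(x)\Big]\Big).$$
We denote its expectation by $\langle\cdot\rangle_{F,f}$ and its variance by $\mathrm{Var}_{F,f}$. An *observable* is a smooth function $O:\mathcal Z\to\mathbb R$ whose derivatives of each positive order are bounded.

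### 2.3 Homogenization

Define
$$W_T(F)=-\lim_{N\to\infty}\frac T{N^d}\log\int_{\mathcal U_F}e^{-\beta E},\qquad \bar O_T(F)=\lim_{N\to\infty}\langle O(Du(0))\rangle_{F,0}.\tag{2.1}$$
The choice $O(z)=z_{(0,\alpha)}$, taken componentwise, defines the thermal shifts $\chi_{T,\alpha}(F)$; we set $\chi_{T,1}=0$. The homogenized problem is
$$-\operatorname{div}W_T'(\nabla u^0)=f,\qquad u^0(X)-FX\ \text{ periodic on }\mathbb T^d,\tag{2.2}$$
and the corrected solution is
$$u^{\rm c}_\alpha(x)=Nu^0(\epsilon x)+\chi_{T,\alpha}(\nabla u^0(\epsilon x)).$$

At zero temperature, let $z_F=(Fr+\chi_\alpha)_{(r,\alpha)}$ minimize $V$ over small shifts with $\chi_1=0$, and put $W_0(F)=V(z_F)$. The dynamical matrix is $\mathcal D_F(k)=\hat D(k)^*V''(z_F)\hat D(k)$, where $\hat D$ is the Fourier symbol of $D$.

### 2.4 HQC Formulation

Take the uniform Kuhn triangulation of $\mathbb T^d$ with mesh size $h$. The HQC solution $u_h^0$ is piecewise affine, $u_h^0(X)-FX$ is periodic, and
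$$\int_{\mathbb T^d}W_T'(\nabla u^0_h):\nabla v_h=\int_{\mathbb T^d}f\cdot v_h\tag{2.3}$$
for all periodic piecewise affine $v_h$.

### 2.5 Main Results

**Assumptions.** There are a symmetric matrix $\mathsf B$ on $\mathcal Z$ and a constant $c_0>0$ such that the following hold.

**0.** $V$ is smooth near $0$, $V(0)=0$, and $\sum_xV'(0)\cdot Dv(x)=0$ for all $v\in\mathcal U_0$.

**1.** $V(z)\ge V'(0)\cdot z+\frac12\mathsf Bz\cdot z$ for all $z\in\mathcal Z$.

**2.** $\sum_x\mathsf BDv(x)\cdot Dv(x)\ge c_0\|Dv\|^2$ for all $N$ and all $v\in\mathcal U_0$.

Thus the reference state is an equilibrium, and the energy lies above some harmonic energy with stable phonons. The matrix $\mathsf B$ may be indefinite, which is what admits frame indifference (Section 6). Away from $0$ we assume no regularity and no upper bound.

Constants $C$ may depend on $V$, $O$ and $\theta$, but never on $N$, $T$, $h$, $F$ or $f$. We first record that the homogenized problem is meaningful. For simple lattices and smooth potentials, the regularity of the free energy goes back to [2].

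**Proposition 2.1.** *Under Assumptions 0–2 there are $\delta_*,T_*>0$ such that the limits (2.1) exist for $|F|\le\delta_*$ and $0<T\le T_*$. On this ball $W_T'$ is bounded in $C^3$ and $\bar O_T$ is Lipschitz, uniformly in $T$. Moreover,*
$$W_T(F)-W_T(0)=W_0(F)+\frac T2\int_{[-\pi,\pi]^d}\log\frac{\det\mathcal D_F(k)}{\det\mathcal D_0(k)}\,\frac{dk}{(2\pi)^d}+O(T^2).\tag{2.4}$$

Our main result is the following.

**Theorem 2.2 (Cauchy–Born rule).** *Let Assumptions 0–2 hold and let $\theta\in(0,1)$. There are $\delta,T_0,N_0>0$ with the following property. If*
$$0<T\le T_0,\qquad N\ge N_0,\qquad |F|+\|f\|_{C^{1/2}}\le\delta,$$
*then (2.2) has a solution $u^0\in C^{2,1/2}$ with $|\nabla u^0|\le\delta_*$, unique up to a constant. For every observable $O$ and every $\gamma:\mathcal L\to\mathbb R$,*
$$\max_{x\in\mathcal L}\big|\langle O(Du(x))\rangle_{F,f}-\bar O_T(\nabla u^0(\epsilon x))\big|\le C\epsilon^{1-\theta},\tag{2.5}$$
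$$\mathrm{Var}_{F,f}\Big(\sum_x\gamma(x)O(Du(x))\Big)\le CT\|\gamma\|^2 .\tag{2.6}$$
*In particular, $\|\langle Du\rangle_{F,f}-Du^{\rm c}\|_\infty\le C\epsilon^{1-\theta}$.*

Apply (2.6) to the components of a unit flow of least energy from $x$ to $y$. This shows that $u_1(x)-u_1(y)$ has variance at most $CT$ if $d\ge3$, and at most $CT\log(2+|x-y|)$ if $d=2$. Hence the random displacement stays close to its mean.

**Theorem 2.3 (a priori estimate).** *In the setting of Theorem 2.2, problem (2.3) has a solution with $|\nabla u_h^0|\le\delta_*$, unique up to a constant, and*
$$\max_{x\in\mathcal L}\big|\langle O(Du(x))\rangle_{F,f}-\bar O_T(\nabla u_h^0(\epsilon x))\big|\le C(h^{1-\theta}+\epsilon^{1-\theta}).$$
*Here $\nabla u_h^0(\epsilon x)$ may be evaluated in any element containing $\epsilon x$.*

## 3 Reduction to a Convex Hamiltonian

Subtracting $V'(0)\cdot z$ from $V$ changes $E$ on $\mathcal U_F$ by the constant $N^dV'(0)\cdot\hat F$. We therefore assume $V'(0)=0$. Put
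$$\mathsf A=V''(0),\qquad Q(v,w)=\sum_x\mathsf ADv(x)\cdot Dw(x).$$
Then $\mathsf A\ge\mathsf B$, so $Q(v,v)\ge c_0\|Dv\|^2$.

We choose the constants in the following order.

- Define $s>1$ by $s^{-5}=1-c_0/(2|\mathsf A|)$.
- Fix an integer $m\ge\max(d^2+1,8/\theta)$. Put $p=4dm/\theta$ and $\kappa=1/((4d+4)m)$.
- Take $M$ larger than each of the finitely many exponents below that depend only on $d$ and $m$.
- Take $\eta\in(0,c_0/8]$ as small as Lemma 3.2 and (4.3) require.
- Take $\beta$ and $N$ sufficiently large, independently of each other.

By linearity we may assume that the derivatives of $O$ of orders $1,\dots,m+2$ are bounded by $1$.

Cutting off $V-\frac12\mathsf Az\cdot z$ near the origin gives a smooth function $\tilde V$ and a number $\delta_0>0$ such that
$$\tilde V=V\ \text{ for }|z|\le\delta_0,\qquad |\tilde V''-\mathsf A|\le\eta,\qquad \tilde V-\tfrac12\mathsf Az\cdot z\ \text{ has compact support}.$$

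### 3.1 The Construction

Let $a=(\varphi,\lambda):\mathbb Z^d\to\mathbb C^d\times\mathbb C$ be a field of parameters, with maximum norm $|a|$. Set
$$H_0^a=\beta\sum_x\big[\tilde V(Du(x))-\varphi(x)\cdot u_1(x)-\lambda(x)O(Du(x))\big],$$
$$K_0(S)=\prod_{x\in S}\big(e^{\beta(\tilde V-V)(Du(x))}-1\big).$$
On the torus, $e^{-H_0^a}\sum_{S\subset\mathcal L}K_0(S)$ is the exact Boltzmann weight with sources $a$. We use the scales
$$R_k=\beta^{(3/2)^k},\qquad \rho_k=R_{k+1}/20,\qquad \omega_k=R_k^{-2d-2},\qquad \tau_k=R_k^{-9M}.$$

A function is *local on* a set if it depends only on the values of $u$ and $a$ there, and is unchanged when a constant is added to $u$. We construct on $\mathbb Z^d$ formal sums $H_k^a$ and functions $K_k^a(S)$, for finite $S$, with the following properties. All objects are translation covariant and real for real $a$, and $\partial^i$ denotes any partial derivative of order $i$.

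**(P1)** $H_k^a=H_0^a-\sum_{j<k}\sum_x\log(1+J^a_{j,x})$. Here $J_{j,x}^a$ is local on $B(x,2\rho_j)$ and holomorphic in $|a|<\omega_j$, and $|\partial_u^iJ^a_{j,x}|\le C\tau_j\omega_j^{-i}$ for $0\le i\le m+2$.

**(P2)** $K_k^a(S)$ is local on the $R_k$-neighborhood of $S$ and holomorphic in $|a|<\omega_k$. Also $K_k^a(\emptyset)=1$, and $K_k^a(S\cup S')=K_k^a(S)K_k^a(S')$ if $\operatorname{dist}(S,S')>R_k$.

We first note some consequences of (P1). Each difference $u_\alpha(y)-u_1(x)$ is a sum of components of $Du$ along a fixed lattice path. In this way we also regard $J_{j,x}^a$ as a function of an arbitrary field $z$ in place of $Du$. By Cauchy's estimate and the choice of $M$,
$$\sum_{i=0}^{m+2}\ \sum\big|\partial^i_{(z,a)}\log(1+J_{j,x}^a)\big|\le R_j^{-8M}\qquad(|a|\le\omega_j/2),\tag{3.1}$$
where the inner sum runs over all partial derivatives of order $i$. Every term of $H_k^a$ has range at most $R_k$. For $j\le k$, $|a|,|a'|\le\omega_k$ and $2\le i\le m+2$, it follows from (3.1) that
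$$|\partial_u(H_k^a-H_k^{a'})|\le C\beta|a-a'|,\qquad |\partial_u(H_k^a-H_j^a)|\le R_j^{-M},\qquad |\partial_u^iH_k^a|\le C\beta,\tag{3.2}$$
$$|\delta^2H_k^a(v,w)-\beta Q(v,w)|\le2\eta\beta\|Dv\|\,\|Dw\|.\tag{3.3}$$
Thus for real $a$ the Hessian dominates the square of the norm
$$|v|_\beta:=(\beta c_0/2)^{1/2}\|Dv\|,$$
and Lemma A.1 applies.

Assume (P1) and (P2) at level $k$, and drop the index $k$ from $R,\rho,\omega,\tau$. For $v$ supported in $B(x,\rho)$, the Poincaré inequality gives
$$\sum_y|v(y)|\le C\rho^{1+d/2}\|Dv\|\le CR^{3d/2}\|Dv\|.\tag{3.4}$$

**Step 1: averaging.** Let $P_x^a$ be the normalized integral with weight $e^{-H_k^a}$ over the variables in $B(x,\rho)$, the other variables being frozen. Define
$$K_k^*(S)=\sup_{|a|<\omega_k}|K_k^a(S)|,\qquad \mathcal M_x=\big(P_x^0[K_k^*(\{x\})^s]\big)^{1/s},\qquad \bar K_x^a=P_x^aK_k^a(\{x\}).$$

**Lemma 3.1.** *Suppose that $\mathcal M_x(u')<\infty$ and $\max_{B(x,2\rho)}|u-u'|<\omega$. Then $\bar K_x^a(u)$ is well defined and holomorphic in $|a|<\omega$, and*
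$$|\partial_u^i\bar K_x^a(u)|\le C\omega^{-i}\mathcal M_x(u')\qquad(0\le i\le m+2).$$

*Proof.* Write $v$ for the variables in $B(x,\rho)$, and let $\nu\propto e^{-H_k^0(v,u')}dv$. Let $\Psi$ be $H_k^a(v,u)-H_k^0(v,u')$ minus its $\nu$-mean. The function $K_k^a(\{x\})$ does not depend on the frozen variables, so
$$\bar K_x^a(u)=\nu\big(K_k^a(\{x\})e^{-\Psi}\big)\big/\nu(e^{-\Psi}).$$
By (3.2), $|\partial_v\Psi|\le CR\omega$. By (3.4), $\Psi$ has Lipschitz constant at most $CR^{-2}$ for the norm $|\cdot|_\beta$. Lemma A.1(a) then gives $|\nu(e^{-\Psi})-1|\le\frac12$, and it bounds every fixed moment of $e^{|\Psi|}$.

The functions $\partial_u\Psi$ are centered and have Lipschitz constant at most $C\beta R^{3d/2}\le C\omega^{-1}$. The higher derivatives of $\Psi$ in $u$ are bounded by $C\beta$. Now differentiate under the integral and apply Hölder's inequality with exponent $s$. ∎

At points $u$ not covered by the lemma, put $\bar K_x^a=0$. Then $|\bar K_x^a|\le C\mathcal M_x$ everywhere.

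Let $I(S)$ be the set of points of $S$ at distance more than $4\rho$ from all other points of $S$. Suppressing $a$, define
$$K^\sharp(S)=K_k(S\setminus I(S))\prod_{x\in I(S)}\bar K_x .$$

**Step 2: extraction.** Take the indicator function of the $\omega/2$-neighborhood, in the maximum norm, of the set $\{\mathcal M_x\le\tau\}$. Convolve it with a product mollifier supported within distance $\omega/4$ of the origin. The result $\zeta_x$ takes values in $[0,1]$ and satisfies $|\partial_u^i\zeta_x|\le C\omega^{-i}$. It equals $1$ on $\{\mathcal M_x\le\tau\}$ and vanishes at distance more than $3\omega/4$ from that set.

Put $J_{k,x}=\zeta_x\bar K_x$. By Lemma 3.1, (P1) holds at level $k+1$. Note that this requires no bound on $K_k$. Next define
$$K^\flat(U)=\sum_{S\cup S'=U}K^\sharp(S)\prod_{x\in S'}\big((1+J_{k,x})^{-1}-1\big),$$
where $S$ and $S'$ may overlap. This function is local on the $2\rho$-neighborhood of $U$, and it factorizes over sets at distance more than $4\rho$. For a single point,
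$$K^\flat(\{x\})=\frac{(1-\zeta_x)\bar K_x}{1+J_{k,x}},\qquad\text{hence}\qquad |K^\flat(\{x\})|\le C\mathcal M_x1_{\{\mathcal M_x>\tau\}}\le C\tau^{-8}\mathcal M_x^9.\tag{3.5}$$

**Step 3: thinning.** Call $S\subset U$ *dominating* if every point of $U$ lies within $4\rho$ of $S$. Let $\pi(U,\cdot)$ be the uniform probability on the dominating subsets of least cardinality, and define
$$K_{k+1}(S)=\sum_U\pi(U,S)K^\flat(U).$$
The weights $\pi$ also factorize over sets $U$ at distance more than $4\rho$. Since $R_{k+1}=20\rho$, property (P2) follows at level $k+1$.

Join two points of $U$ when their distance is at most $4\rho$, and color a spanning forest of this graph with two colors. Either color class dominates $U\setminus I(U)$. Therefore
$$\pi(U,S)>0\quad\Longrightarrow\quad |U|+|I(U)|\ge2|S|.\tag{3.6}$$

If $N\ge100R_n$, the same formulas define $H_k^a$ and $K_k^a(S)$ on $\mathcal U_F$ for $k\le n$, periodic $a$ and $S\subset\mathcal L$. The function $K_k^a(\{x\})$ is built from subsets of $B(x,R_k)$, so it is the same as on $\mathbb Z^d$. In particular, the functions $J_{k,x}^a$ do not depend on $N$ or $F$.

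### 3.2 A Hypercontractive Estimate

Fix $n\ge0$ and $a_0=(\varphi,0)$, where $\varphi$ is real, periodic and has sum zero. If $n\ge1$, assume $N\ge100R_n$ and $|\varphi|<\omega_n$. Let $\mu\propto e^{-H_n^{a_0}}$ be the corresponding probability measure on $\mathcal U_F$, and write $L^q=L^q(\mu)$.

**Lemma 3.2.** *There is $b>0$, independent of $k,n,N$ and $\beta$, with the following property. If $k<n$ and the points of $I\subset\mathcal L$ have mutual distances greater than $4\rho_k$, then*
$$\Big\|\prod_{x\in I}\mathcal M_x\Big\|_{L^{q}}\le C^{|I|}\,\|K_k^*(I)\|_{L^{s^2}}\qquad\text{for }q=R_k^b.$$

*Proof.* Put $\Lambda=6^{\lceil\eta^{-2}\rceil}$, and take radii with $R\le\ell'$ and $\Lambda\ell'\le\ell\le\rho$. Let $\Omega=\bigcup_{x\in I}B(x,\ell)$, and let $P^\ell$ be the normalized integral with weight $e^{-H_k^0}$ over the variables in $\Omega$. Let $g=\prod_{x\in I}g_x$, where $g_x\ge0$ is local on $B(x,\ell')$. We claim that
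$$\|P^\ell g\|_{L^{2q}}\le e^{C|I|/q}\|g\|_{L^q}\qquad(q\ge s).\tag{3.7}$$
In the proof of this claim the constants do not depend on $\eta$.

*An almost harmonic shift.* Take $u,u'\in\mathcal U_F$ and put $w=u-u'$. Let $\bar w$ equal $w$ outside $\Omega$ and satisfy $Q(\bar w,v)=0$ for all $v$ supported in $\Omega$. Then $\|D\bar w\|\le C\|Dw\|$.

By the pigeonhole principle, for each $x\in I$ there is $r=6^j\ell'\le\ell/6$ such that
$$e_x:=\sum_{B(x,6r)\setminus B(x,r)}|D\bar w|^2\le\eta^2\sum_{B(x,\ell)}|D\bar w|^2 .$$
Let $c_x$ be the mean of $\bar w_1$ on this annulus. Let $v_x$ be $\bar w-c_x$ multiplied by a cutoff that equals $1$ on $B(x,2r)$, vanishes outside $B(x,4r)$, and has differences $O(1/r)$. Then
$$c_0\|Dv_x\|^2\le Q(v_x,v_x)=Q(v_x-\bar w,v_x)\le Ce_x .$$
For the last step, only sites of the annulus contribute to $Q(v_x-\bar w,v_x)$, and the Poincaré inequality holds on the annulus because $d\ge2$.

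Hence $\hat w=\bar w-\sum_xv_x$ equals $w$ outside $\Omega$ and is constant on each $B(x,\ell')$. It satisfies
$$\|D\hat w\|\le C\|Dw\|,\qquad |Q(\hat w,v)|\le C\eta\|Dw\|\,\|Dv\|\quad\text{for $v$ supported in }\Omega.\tag{3.8}$$

*A Harnack inequality.* Let $\nu$ be $\mu$ conditioned to equal $u'$ outside $\Omega$. Translation by $\hat w$ changes the exterior values from $u'$ to $u$ and leaves $g$ unchanged. Thus $P^\ell g(u)=\nu(ge^{-\Psi})/\nu(e^{-\Psi})$, where
$$\Psi=\big[H_k^0(\cdot+\hat w)-H_k^0\big]+\big[H_k^0-H_n^{a_0}\big].$$
We estimate Lipschitz constants in the variables in $\Omega$, for the norm $|\cdot|_\beta$. By (3.3) and (3.8), the first bracket has constant at most $C\eta|u-u'|_\beta$. By (3.2) and (3.4), the second has constant at most $|I|^{1/2}$. Lemma A.1(b) gives
$$(P^\ell g(u))^q\le\exp\big(C|I|+C\eta^2|u-u'|_\beta^2\big)\ \mu\big(g^q\mid u'\text{ outside }\Omega\big).$$
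Choose $\eta$ so that $C\eta^2\le\frac16$. Then Lemma A.1(c) gives (3.7).

*Iteration.* The function $P^\ell g$ is a product of functions local on the cubes $B(x,2\ell)$. Also $P^{\ell_2}P^{\ell_1}=P^{\ell_2}$ for $\ell_1\le\ell_2$. Since $\rho/R=R^{1/2}/20$, we can apply (3.7) at least $c\log R$ times while passing from radius $R$ to radius $\rho$, with $c=c(\eta)>0$. The exponent doubles each time, so the constants multiply to at most $C^{|I|}$.

Start with $q=s$ and $g=\prod_{x\in I}K_k^*(\{x\})^s$. The factors depend on disjoint sets of parameters, so $g=K_k^*(I)^s$. Finally, $P^\rho g=\prod_{x\in I}\mathcal M_x^s$. ∎

### 3.3 The Remainder

**Proposition 3.3.** *There is $\delta_1>0$, independent of $n,N$ and $\beta$, with the following property. If*
$$\max_x|\mu(Du(x))|\le\delta_1,\tag{3.9}$$
*then $\|K_n^*(S)\|_{L^s}\le R_n^{-10M|S|}$ for all $S\subset\mathcal L$. Moreover, for $a=(\varphi,\lambda)$ with $|\lambda|<\omega_n$,*
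$$\int_{\mathcal U_F}e^{-H_0^a}\sum_SK_0(S)=\int_{\mathcal U_F}e^{-H_n^a}\sum_SK_n^a(S).\tag{3.10}$$

*Proof.* Put $q_0=s^3$ and $1/q_{k+1}=1/q_k+10R_k^{-b}$. For large $\beta$ we have $q_k\ge s^2$ for all $k$. We prove by induction on $k\le n$ that
$$\|K_k^*(S)\|_{L^{q_k}}\le R_k^{-10M|S|}.\tag{3.11}$$
The measure $\mu$ is the same at all levels.

*The case $k=0$.* Let $\mathsf E=\mathsf A-\mathsf B+2\eta\,\mathrm{Id}$, a positive matrix. By Assumption 1, and since $\tilde V=V$ for $|z|\le\delta_0$,
$$|e^{\beta(\tilde V-V)(z)}-1|\le\exp\big(\tfrac\beta2(\mathsf Ez\cdot z-\eta\delta_0^2)\big).$$
By Assumption 2 and the choice of $s$ and $\eta$,
$$\sum_{x\in\mathcal L}\mathsf EDv\cdot Dv\le Q(v,v)-(c_0-2\eta)\|Dv\|^2\le s^{-5}\big(Q(v,v)-2\eta\|Dv\|^2\big).$$
Consider the centered random vector
$$X=s^2\beta^{1/2}\big(\mathsf E^{1/2}(Du(x)-\mu(Du(x)))\big)_{x\in S}.$$
By (3.3) and Lemma A.1(a), $\mu(e^{t\cdot X})\le e^{|t|^2/(2s)}$ for every vector $t$. Integrating over a standard Gaussian $t$ gives $\mu(e^{|X|^2/2})\le C^{|S|}$, because $s>1$.

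By (3.9) and Young's inequality, $s^3\beta\sum_S\mathsf EDu\cdot Du\le|X|^2+C\beta\delta_1^2|S|$. Therefore
$$\mu\big(|K_0(S)|^{s^3}\big)\le\big(Ce^{C\beta\delta_1^2-\beta\eta\delta_0^2/2}\big)^{|S|}.$$
This implies (3.11) for $k=0$ if $\delta_1$ is small and $\beta$ is large.

*The induction step.* Factorization and (3.5) give, uniformly in $|a|<\omega$,
$$|K^\flat(U)|\le C^{|U|}\prod_{x\in I(U)}\big(\tau^{-8}\mathcal M_x^9\big)\sum_{S\cup S'=U\setminus I(U)}\tau^{|S'|}K_k^*(S\setminus I(S))\prod_{x\in I(S)}\mathcal M_x.$$
Apply Hölder's inequality to the three random factors, with exponents $R^b/9$, $q_k$ and $R^b$. Use Lemma 3.2, (3.11) and the identity $\tau^{-8}R^{-90M}=\tau^2$. There are at most $3^{|U|}$ pairs $(S,S')$, so
$$\big\|\sup_a|K^\flat(U)|\big\|_{L^{q_{k+1}}}\le(C\tau)^{|U|+|I(U)|}.$$
If $\pi(U,S)>0$, then $U$ lies in the $4\rho$-neighborhood of $S$. By (3.6), the last exponent is at least $\frac{17}9|S|+\frac1{18}|U|$. Summing over $U$ gives
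$$\|K_{k+1}^*(S)\|_{L^{q_{k+1}}}\le(CR^{-17M})^{|S|}\,(1+CR^{-M/2})^{(9\rho)^d|S|}\le R^{-15M|S|}.$$
This is (3.11) at level $k+1$.

*The identity.* No term of $H_k^a$ meets two of the cubes $B(x,\rho)$, $x\in I(S)$. The function $K_k(S\setminus I(S))$ does not depend on the variables in these cubes. Integrating over them first gives
$$\int e^{-H_k^a}K_k(S)=\int e^{-H_k^a}K^\sharp(S).$$
Here we may pin an atom outside the cubes, since $\varphi$ has sum zero. The bounds above justify Fubini's theorem: $\mathcal M_x<\infty$ almost everywhere, and $H_k^a-H_n^{a_0}$ is Lipschitz. Steps 2 and 3 give the pointwise identities
$$e^{-H_k^a}\sum_SK^\sharp(S)=e^{-H_{k+1}^a}\sum_UK^\flat(U)=e^{-H_{k+1}^a}\sum_SK_{k+1}(S).$$
This proves (3.10). ∎

Condition (3.9) must hold at every site, and under a load it does not follow from symmetry. We verify it in Section 5 by an analysis of the convex model that does not use Proposition 3.3.

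## 4 Regularity of the Convex and the Homogenized Problems

### 4.1 A Langevin Representation

In this section $a$ is real and periodic, $\sum\varphi=0$ and $|a|\le\eta/2$. If $n\ge1$, we also require $|a|\le\omega_n$ and $N\ge100R_n$. Constants do not depend on $n$. Write
$$TH_n^a(u)=\tfrac12Q(u,u)+\Phi^a(Du)-\sum_x\varphi(x)\cdot u_1(x),$$
where $\Phi^a$ is defined on all fields $z:\mathcal L\to\mathcal Z$ as explained before (3.1). Put
$$\mathcal N^a=\nabla_z\Phi^a,\qquad O_x^a=-\partial_{\lambda(x)}\Phi^a .$$
The function $O_x^a$ is the effective observable at $x$.

By (3.1), $\mathcal N^a$ is bounded and $|\mathcal N^a(0)|\le|\lambda|+\beta^{-M}$. The derivatives of $\Phi^a$ in $(z,a)$ of orders $2,\dots,m+2$ have kernels whose absolute sums over all sites but one are bounded. They therefore obey Hölder's inequality as multilinear forms. In particular, $\nabla_z\mathcal N^a$ has norm at most $2\eta$ for every $\|\cdot\|_r$. The same bound (3.1) gives
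$$|\mathcal N^a(z)(x)-\mathcal N^{a'}(z')(x)|+|O_x^a(z)-O_x^{a'}(z')|\le C|a-a'|+C\max_y\frac{|z(y)-z'(y)|}{1+|x-y|}.\tag{4.1}$$

For $\xi:\mathcal L\to\mathcal Z$ define $\Gamma\xi=Dv$, where $v\in\mathcal U_0$ solves $Q(v,w)=\sum\xi\cdot Dw$ for all $w\in\mathcal U_0$. Then $\Gamma$ is a symmetric convolution operator, and $\Gamma\mathsf ADv=Dv$ for $v\in\mathcal U_0$. Choose a field $\xi_\varphi$ with $\sum\xi_\varphi\cdot Dw=\sum\varphi\cdot w_1$ for all $w\in\mathcal U_0$.

Let $(b_t)_{t\in\mathbb R}$ be a Brownian motion in the Euclidean space $(\mathcal U_0,Q)$. The equation
$$du=-\operatorname{grad}_Q(TH_n^a)\,dt+\sqrt{2T}\,db$$
has a stationary solution whose law at each time is proportional to $e^{-H_n^a}$. By variation of constants, $z=Du$ satisfies
$$z=X+\sqrt T\,G-\Theta\Gamma\mathcal N^a(z),\qquad X=\hat F-\Gamma\mathsf A\hat F+\Gamma\xi_\varphi,\tag{4.2}$$
where
$$(\Theta y)_t=\int_{-\infty}^te^{t'-t}y_{t'}\,dt',\qquad G_t=\sqrt2\int_{-\infty}^te^{t'-t}\,D\,db_{t'}.$$

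By Lemma A.2 we can choose $\eta$ so that
$$2\eta\|\Gamma\xi\|_r\le\tfrac12\|\xi\|_r\qquad(2\le r\le p).\tag{4.3}$$
Then (4.2) is a contraction for $z-\sqrt TG$, with constant $\frac12$. This holds both pathwise in $\sup_t\|\cdot\|_r$ and in the norm
$$[\![z]\!]_r=\sup_t\big(\mathbb E\|z_t\|_r^r\big)^{1/r}.$$
Consequently, any process $\tilde z$ with $[\![\tilde z]\!]_r<\infty$ satisfies
$$[\![z-\tilde z]\!]_r\le2\,[\![\,\tilde z-X-\sqrt TG+\Theta\Gamma\mathcal N^a(\tilde z)\,]\!]_r .\tag{4.4}$$
The Gaussian field $G_t$ has covariance $\Gamma$, so $[\![G]\!]_p\le C$.

### 4.2 Regularity of the Homogeneous States

Let $\varphi=0$, let $\lambda$ be constant, and let $|F|\le1$. Denote the solution of (4.2) by $Z=Z(F,\lambda)$, and put $Y=\mathcal N^a(Z)$. All these processes are driven by the same noise $G$.

**Lemma 4.1.** *Let $\partial^j$ be a derivative in $(F,\lambda)$ of order $j$, where $1\le j\le m$.*

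*(a) $[\![Z]\!]_2\le C(|F|+|\lambda|+\sqrt T)$.*

*(b) For every path of $G$ and every $t$, $\|\partial^jZ_t\|_{p/j}+\|\partial^jY_t\|_{p/j}\le C$.*

*(c) If $G$ is changed by $\Delta G$, then $\|\Delta\partial^jY_t\|\le CN^{dj/p}\sup_{t'}\|\Delta G_{t'}\|$.*

*Proof.* Part (a) is (4.4) with $\tilde z=0$.

The implicit function theorem in the space of bounded continuous paths shows that $Z-\sqrt TG$ is $C^m$ in $(F,\lambda)$. Differentiation gives
$$\partial^jZ+\Theta\Gamma\,\nabla_z\mathcal N^a(Z)\,\partial^jZ=\partial^jX-\Theta\Gamma\,\Xi_j .$$
Here $\Xi_j$ is a sum of derivatives of $\mathcal N^a$ applied to factors $\partial^{j_1}Z,\dots,\partial^{j_l}Z$, with $1\le j_i<j$ and $\sum j_i\le j$. Induction, Hölder's inequality and (4.3) give (b). In particular, $\|\partial^jZ_t\|_\infty\le CN^{dj/p}$.

For (c), the contraction property with $r=2$ gives $\sup_t\|\Delta Z_t\|\le C\sup_t\|\Delta G_t\|$. Now subtract the equations for $\partial^jZ$ belonging to the two paths. Apart from the contracting term, each term contains one difference $\Delta\partial^iZ$ with $0\le i<j$. It is multiplied by derivatives of $Z$ of total order at most $j-i$. Estimate the difference in $\|\cdot\|$ and the other factors in $\|\cdot\|_\infty$. By induction this proves the bound for $\Delta\partial^jZ$, and then for $\Delta\partial^jY$. ∎

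By translation invariance, the means $\bar Z=\mathbb EZ_t(x)$ and $\bar Y=\mathbb EY_t(x)$ do not depend on $(t,x)$. Since $\bar Z-\hat F$ is a constant field of the form $Dv$ with $v\in\mathcal U_0$,
$$\bar Z_{(r,\alpha)}=Fr+\chi_\alpha,\qquad\chi_1=0,\tag{4.5}$$
for some shifts $\chi_\alpha$. Put $\sigma=\mathsf A\bar Z+\bar Y$. Taking expectations in (4.2) gives $\Gamma\sigma=0$, that is, $\sum_x\sigma\cdot Dv(x)=0$ for all $v\in\mathcal U_0$.

Define the free energy of the convex model by
$$\mathcal F_{N,n}(F,\lambda)=-TN^{-d}\log\int_{\mathcal U_F}e^{-H_n^a}.$$
Testing $\sigma$ with constant shifts, and differentiating under the integral, we obtain
$$\sum_r\sigma_{(r,\alpha)}=0\ \ (\alpha\ne1),\qquad \partial_F\mathcal F_{N,n}=\sum_{(r,\alpha)}\sigma_{(r,\alpha)}\otimes r,\qquad -\partial_\lambda\mathcal F_{N,n}=\mathbb E\,O_x^a(Z_t).\tag{4.6}$$
By Lemma 4.1, the derivatives of $\mathcal F_{N,n}$ of orders $1,\dots,m$ are bounded. For the same reason $\bar Z$ and $\sigma$ are Lipschitz in $F$.

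### 4.3 The Thermodynamic Limit

From now on $n=n(N)$ is the largest index with $R_n\le N^\kappa$, and $n=0$ if there is none. In either case
$$R_n\ge N^{2\kappa/3},\qquad\text{hence}\qquad R_n^{-M}\le\epsilon .\tag{4.7}$$
For large $N$, all parameters with $|a|\le N^{-1/(2m)}$ meet the size conditions of Section 4.1.

**Lemma 4.2.** *There are functions $W$ and $\bar O$ on $\{|F|\le\frac12\}$ such that, at $\lambda=0$,*
$$|\mathcal F_{N,n}-W|+|\partial_F\mathcal F_{N,n}-W'|+|\partial_\lambda\mathcal F_{N,n}+\bar O|\le C\epsilon^{1-\theta/2}.\tag{4.8}$$
*Moreover, $W'$ is bounded in $C^3$ and $\bar O$ is Lipschitz, uniformly in $T$. For small $F$ the function $W$ satisfies (2.4).*

*Proof.* Fix $n=n(N)$, $|F|\le1$ and $|\lambda|\le N^{-1/(2m)}$. Consider a torus whose side $L\le2N^2$ is a multiple of $N$. Let $\Sigma$ be the set of sites having some coordinate in $[0,N^\kappa]$ modulo $N$. Write $u=Fx+v$, and let $e^{-\psi}$ be the probability density of $v|_\Sigma$. It has $l\le CL^dN^{\kappa-1}$ variables.

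The interaction has range at most $N^\kappa$, so fixing $v=0$ on $\Sigma$ decouples the remaining cubes. Thus
$$\int e^{-H_n^a}=e^{\psi(0)}A_N^{(L/N)^d},$$
where $A_N$ does not depend on $L$.

We next bound $\psi(0)$. Prékopa's theorem and the Poincaré inequality give $\psi''\ge c\beta L^{-C}$, and differentiation under the integral gives $\psi''\le C\beta$. Comparison with Gaussian integrals then yields $|\min\psi|\le Cl\log(\beta L)$.

Let $\bar v$ be the mean of $v|_\Sigma$, and let $v_*$ be the minimizer of $\psi$. By Jensen's inequality, convexity and integration by parts,
$$\psi(\bar v)-\min\psi\le\mathbb E\big[\psi'(v)\cdot(v-v_*)\big]=l .$$
Hence $|\psi'(\bar v)|^2\le C\beta l$. Also $|\bar v|^2\le Cl$, by (4.5) and Lemma 4.1(a). Taylor's formula gives $0\le\psi(0)-\min\psi\le C\beta l$. Altogether,
$$|\mathcal F_{L,n}+TN^{-d}\log A_N|\le CN^{2\kappa-1},\qquad\text{and so}\qquad|\mathcal F_{L,n}-\mathcal F_{N,n}|\le CN^{2\kappa-1}.$$

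Let $N\le N'\le2N$. We take $L=NN'$ and repeat the argument with period $N'$. This gives $|\mathcal F_{N,n}-\mathcal F_{N',n}|\le CN^{2\kappa-1}$. On an interval of length $\ell=N^{-1/m}$ we have the interpolation inequality
$$|g'|\le C\big(\ell^{-1}\sup|g|+\ell^{m-1}\sup|g^{(m)}|\big).$$
So at $\lambda=0$ and $|F|\le\frac12$, the first derivatives of the two free energies differ by at most $CN^{2\kappa+1/m-1}\le C\epsilon^{1-\theta/2}$.

Replacing $n$ by $n(N')$ changes $\mathcal F_{N',n}$ and its first derivatives by at most $CR_n^{-M}\le C\epsilon$. This follows from (3.1), (4.4) and (4.6). Summation over dyadic values of $N$ proves (4.8). The uniform derivative bounds pass to the limit, and $m\ge8$.

It remains to prove (2.4). Since $|\mathcal F_{N,n}-\mathcal F_{N,0}|\le\beta^{-M}$, we may take $n=0$. Insert $\tilde z=\sum_{j=0}^3T^{j/2}z^{(j)}$ in (4.2) and match powers of $\sqrt T$. The term $z^{(0)}$ is deterministic. For $j\ge1$, $z^{(j)}$ solves a linear equation of the type in Lemma 4.1. It satisfies $[\![z^{(j)}]\!]_{p/j}\le C$ and has parity $(-1)^j$ in $G$.

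Taylor's formula and (4.4) give $[\![Z-\tilde z]\!]_2\le CT^2$. Terms that are odd in $G$ have mean zero, so $\sigma=\sigma^{(0)}+T\sigma^{(2)}+O(T^2)$ uniformly in $N$. Integration in $F$ gives an expansion of the same form for $\mathcal F_{N,0}(F,0)-\mathcal F_{N,0}(0,0)$.

Its coefficients can be computed at fixed $N$ by Laplace's method. The convex energy has a unique minimizer, which is therefore homogeneous, and for small $F$ this minimizer has $Du=z_F$. So the coefficients are $W_0(F)$ and, up to $O(N^{-d})$, the Riemann sum for the integral term in (2.4). The integrand is bounded, and it is continuous for $k\ne0$. Let $N\to\infty$. ∎

### 4.4 The Homogenized Problem

Let $\mathbb C=W_0''(0)$. Letting the wave vector tend to zero in the inequality $Q(v,v)\ge c_0\|Dv\|^2$ gives
$$\mathbb C(\xi\otimes k):(\xi\otimes k)\ge c_0|\xi|^2|k|^2 .$$
By Plancherel's identity, $\int\mathbb C\nabla v:\nabla v\ge c_0\int|\nabla v|^2$ for periodic $v$.

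By (2.4) and interpolation, $W''\to W_0''$ uniformly near $0$ as $T\to0$. Thus $|W''-\mathbb C|$ is as small as we wish on $\{|F|\le2\delta_*\}$ when $\delta_*$ and $T$ are small. Schauder estimates and the implicit function theorem now give a solution of (2.2), with $W$ in place of $W_T$, such that
$$\|\nabla u^0\|_{C^{1,1/2}}\le C\big(|F|+\|f\|_{C^{1/2}}\big).\tag{4.9}$$
The constants are uniform in $T$. Coercivity gives uniqueness among solutions with $|\nabla u^0|\le\delta_*$, and likewise for (2.3).

## 5 Proof of the Main Results

### 5.1 Two-Scale Expansion

Let $a_0=(f^\epsilon,0)$, and let $\mu\propto e^{-H_n^{a_0}}$. Let $z$ be the corresponding solution of (4.2), and let $u^0$ be as in Section 4.4. We also allow $f=0$ with any $|F|\le\delta_*$. Using the homogeneous states with $\lambda=0$, define
$$F_x=\nabla u^0(\epsilon x),\qquad \tilde z_t(x)=Z_t(F_x;x).$$

**Proposition 5.1.** $\ \mathbb E\|z_t-\tilde z_t\|_\infty\le C\epsilon^{1-\theta}$.

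*Proof.* Since $d/p\le\theta/4$, it suffices to bound the residual in (4.4) by $C\epsilon^{1-\theta/2}$ for $r=p$. Put $Y^\circ=Y-\bar Y$. Subtracting the mean from the equation for $Z$ gives $Z=\bar Z+\sqrt TG-\Theta\Gamma Y^\circ$. Hence the residual of $\tilde z$ is $e_1+e_2+e_3$, where
$$e_1=\Theta\Gamma\big[\mathcal N^{a_0}(\tilde z)-Y(F_\bullet;\bullet)\big],$$
$$e_2(x)=\Theta\sum_y\Gamma(x-y)\big[Y^\circ(F_y;y)-Y^\circ(F_x;y)\big],$$
$$e_3=\bar Z(F_\bullet)+\Gamma\bar Y(F_\bullet)-X .$$

*The first term.* By (4.9) and Lemma 4.1(b),
$$|\tilde z_t(y)-Z_t(F_x;y)|\le C\epsilon N^{d/p}|x-y|.\tag{5.1}$$
Since $|a_0|\le\epsilon$, estimates (4.1) and (4.3) give $[\![e_1]\!]_p\le C\epsilon N^{d/p}$.

*The second term.* Fix $x$ and $t$, and let $\mathcal S$ be the sum over $y$ in $e_2(x)$ at time $t$. It is a centered functional of the Brownian motion. A Cameron–Martin shift of norm one changes $G$ by a path with $\sup_t\|\Delta G_t\|\le C$.

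Apply the Sobolev inequality in the $d^2$ variables $F$, at each site separately, and then use Lemma 4.1(c). This gives
$$\sum_y\sup_{|F|\le1}|\partial_F\Delta Y_t(F;y)|^2\le C\sum_{j=1}^{d^2+1}\int_{|F|\le1}\|\Delta\partial_F^jY_t\|^2\,dF\le CN^{\theta/2}.$$
Since $|F_y-F_x|\le C\epsilon|x-y|$, the Cauchy–Schwarz inequality and Lemma A.2 yield
$$|\Delta\mathcal S|\le C\epsilon N^{\theta/4}\Big(\sum_y|y|^2|\Gamma(y)|^2\Big)^{1/2}\le C\epsilon N^{\theta/4}\sqrt{\log N}.$$
Gaussian concentration [22] bounds $(\mathbb E|\mathcal S|^p)^{1/p}$ by a constant times this Lipschitz constant. Hence $[\![e_2]\!]_p\le C\epsilon^{1-\theta/2}$.

*The third term.* With the shifts from (4.5), put $U_\alpha(x)=Nu^0(\epsilon x)+\chi_\alpha(F_x)$. Then $U\in\mathcal U_F$ and $DU(x)=\bar Z(F_x)+O(\epsilon)$. Since $DU-\hat F=\Gamma\mathsf A(DU-\hat F)$, we get
$$\big\|e_3-\Gamma\big(\sigma(F_\bullet)-\xi_{f^\epsilon}\big)\big\|_p\le C\epsilon .$$

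Let $v\in\mathcal U_0$. Write $v_\alpha(x+r)-v_1(x)$ as $(v_\alpha-v_1)(x+r)$ plus a sum of nearest neighbor differences of $v_1$. Shift the summation variable in each term, and use (4.6) and the Lipschitz continuity of $\sigma$. This gives
$$\sum_x\sigma(F_x)\cdot Dv(x)=\sum_{x,i}\partial_F\mathcal F_{N,n}(F_x)e_i\cdot\big(v_1(x+e_i)-v_1(x)\big)+O(\epsilon)\sum_x|Dv(x)| .$$
By (4.8), $\partial_F\mathcal F_{N,n}(F_x)e_i$ differs by $O(\epsilon^{1-\theta/2})$ from the average of $W'(\nabla u^0)e_i$ over the face between the cells centered at $\epsilon x$ and $\epsilon(x+e_i)$. Substitute these averages and sum by parts. By the divergence theorem and the equation for $u^0$, the sum becomes $\sum_xf^\epsilon(x)\cdot v_1(x)$. Therefore
$$\Big|\sum_x\big(\sigma(F_x)-\xi_{f^\epsilon}(x)\big)\cdot Dv(x)\Big|\le C\epsilon^{1-\theta/2}\sum_x|Dv(x)| .$$
Take $Dv=\Gamma\xi$ with $\xi$ arbitrary, and apply Lemma A.2 with the exponent conjugate to $p$. By duality, $\|e_3\|_p\le C\epsilon^{1-\theta/2}$. ∎

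### 5.2 The Cauchy–Born Rule

*Proof of Proposition 2.1 and Theorem 2.2.* Proposition 5.1 and Lemma 4.1(a) give
$$\max_x|\mu(Du(x))|\le C\big(\|\nabla u^0\|_{L^\infty}+\sqrt T+\epsilon^{1-\theta}\big).$$
Thus (3.9) holds if $\delta_*$, $\delta$, $T_0$ and $1/N_0$ are small, and Proposition 3.3 applies.

Let $a=(f^\epsilon,\lambda)$, where $\lambda$ is complex and $|\lambda|\le\lambda_*:=(NR_n)^{-2d-2}$. Let $\mathcal I(\lambda)$ be the left side of (3.10), which is the exact partition function with sources. Put $\mathcal I_n(\lambda)=\int e^{-H_n^a}$. Both functions are holomorphic.

Let $\Psi$ be $H_n^a-H_n^{a_0}$ minus its $\mu$-mean. Its Lipschitz constant is at most $C\beta\lambda_*N^{d/2}$, which is small. As in Lemma 3.1, $|\mu(e^{-\Psi})|\ge\frac12$ and the fixed moments of $e^{|\Psi|}$ are bounded. Proposition 3.3 and (4.7) give
$$\Big|\frac{\mathcal I(\lambda)}{\mathcal I_n(\lambda)}-1\Big|\le C\sum_{S\ne\emptyset}R_n^{-10M|S|}\le CN^dR_n^{-10M}\le R_n^{-9M}.\tag{5.2}$$
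We apply Cauchy's estimate in a direction $\gamma$ with $\|\gamma\|_\infty=1$. The first two derivatives of $\log(\mathcal I/\mathcal I_n)$ at $\lambda=0$ are at most $C\lambda_*^{-2}R_n^{-9M}\le\epsilon$.

The first derivative in $\lambda(x)$ gives
$$\langle O(Du(x))\rangle_{F,f}=\mathbb E\,O_x^{a_0}(z_t)+O(\epsilon).$$
By (4.1), Proposition 5.1 and (5.1), the right side equals $\mathbb E\,O_x^0(Z_t(F_x))+O(\epsilon^{1-\theta})$. By (4.6) and (4.8),
$$\langle O(Du(x))\rangle_{F,f}=\bar O(F_x)+O(\epsilon^{1-\theta}).\tag{5.3}$$

Take $f=0$ and let $N\to\infty$ in (5.2) and (5.3). This shows that the limits (2.1) exist, with $W_T=W$ and $\bar O_T=\bar O$ for $|F|\le\delta_*$. Proposition 2.1 now follows from Lemma 4.2, and (5.3) becomes (2.5).

The second derivative in the direction $\gamma$ gives
$$\mathrm{Var}_{F,f}\Big(\sum_x\gamma(x)O(Du(x))\Big)=\mathrm{Var}_\mu\Big(\sum_x\gamma(x)O_x^{a_0}\Big)-T\mu\big(\partial_\lambda^2\Phi^{a_0}(\gamma,\gamma)\big)+O(T^2\|\gamma\|_\infty^2).$$
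By the kernel bounds of Section 4.1,
$$\Big\|\nabla_z\sum_x\gamma(x)O_x^{a_0}\Big\|\le C\|\gamma\|,\qquad|\partial_\lambda^2\Phi^{a_0}(\gamma,\gamma)|\le C\|\gamma\|^2 .$$
Lemma A.1(a) now gives (2.6). The last assertion of the theorem follows from (2.5) for the coordinate functions of $\mathcal Z$, together with (4.5) and (4.9). ∎

### 5.3 A Priori Estimate

*Proof of Theorem 2.3.* For a matrix field $\xi$ on $\mathbb T^d$, let $\Gamma_h\xi=\nabla v_h$, where $v_h$ is the periodic finite element function with
$$\int\mathbb C\nabla v_h:\nabla w_h=\int\xi:\nabla w_h\qquad\text{for all }w_h .$$
After rescaling, this is a coercive finite range problem on a simple lattice. By Lemma A.2, $\Gamma_h$ is bounded on $L^p$, uniformly in $h$.

By Section 4.4 and a cutoff, $W_T$ coincides near $0$ with a globally defined function $\hat W$ such that $\|\Gamma_h\|\sup|\hat W''-\mathbb C|\le\frac12$. This holds on a fixed ball once $T_0$ is small. The contraction principle gives a solution $u_h^0$ of (2.3) with $\hat W$ in place of $W_T$.

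Let $\mathcal I_h$ be the nodal interpolant. Galerkin orthogonality reads
$$\nabla(u_h^0-\mathcal I_hu^0)=\Gamma_h\Big[\mathbb C\nabla(u_h^0-u^0)-\hat W'(\nabla u_h^0)+\hat W'(\nabla u^0)+\mathbb C\nabla(u^0-\mathcal I_hu^0)\Big].$$
Hence
$$\|\nabla(u_h^0-\mathcal I_hu^0)\|_{L^p}\le C\|\nabla(u^0-\mathcal I_hu^0)\|_{L^p}\le C\delta h .$$
An inverse inequality gives $\|\nabla(u_h^0-u^0)\|_{L^\infty}\le C\delta h^{1-d/p}$. For small $\delta$, the gradient $\nabla u_h^0$ therefore stays in the ball where $\hat W=W_T$. Combine this bound with (2.5) and the Lipschitz continuity of $\bar O_T$. ∎

## 6 Examples

### 6.1 Frame Indifferent Energies

Let the reference positions be $y_\alpha(x)=\mathsf Lx+y_\alpha(0)$ with $\mathsf L$ invertible, and put $z_*=Dy$. Let $\mathcal R$ contain $(r,1)$ for all nonzero $r\in\{0,1\}^d$. Suppose that $V$ is smooth near $0$, that $V(0)=0$, and that
$$V(z)\ge c\operatorname{dist}^2\big(z_*+z,\ SO(d)z_*\big).\tag{6.1}$$
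This is the usual single-well hypothesis, and it allows hard cores and orientation constraints. We verify Assumptions 1 and 2 with a null Lagrangian, following the idea of [16, 10, 2].

Let $\iota(\mathsf G)=\frac12\big((\operatorname{tr}\mathsf G)^2-\operatorname{tr}\mathsf G^2\big)$. For a rotation $\mathsf R$, the nonzero eigenvalues of $\mathsf R-\mathrm{Id}$ come in pairs $\lambda_j,\bar\lambda_j$ with $\operatorname{Re}\lambda_j\le0$. Thus
$$\iota(\mathsf R-\mathrm{Id})=\sum_j|\lambda_j|^2+4\sum_{j<l}\operatorname{Re}\lambda_j\operatorname{Re}\lambda_l\ge\tfrac12|\mathsf R-\mathrm{Id}|^2 .$$
Let $v_z$ be the Kuhn interpolant on $[0,1]^d$ of the values $z_{(r,1)}$, with value $0$ at the origin. Define the quadratic form
$$\mathsf N(z)=\int_{[0,1]^d}\iota(\nabla v_z\,\mathsf L^{-1}).$$
The integrand is a combination of $2\times2$ minors, so $\sum_x\mathsf N(Dv(x))=0$ for all $v\in\mathcal U_0$.

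Write $z=(\mathsf R-\mathrm{Id})z_*+e$, where $|e|$ is the distance in (6.1). Young's inequality gives $\mathsf N(z)\ge c_1|z|^2-C|e|^2$ with $c_1>0$. Hence $V(z)\ge c_2\big(c_1|z|^2-\mathsf N(z)\big)$ for some $c_2>0$. The right side is an admissible form $\frac12\mathsf Bz\cdot z$, with $c_0=2c_1c_2$.

### 6.2 Metastable Crystals

For potentials that allow bonds to break, a stretched crystal is only metastable, and the ensemble has to be restricted. Let $V$ be any finite range potential satisfying Assumption 0, possibly at a large homogeneous prestrain. Assume only phonon stability:
$$\sum_xV''(0)Dv\cdot Dv\ge2c_0\|Dv\|^2\qquad\text{for all $N$ and }v\in\mathcal U_0 .$$
Set $V=+\infty$ outside a sufficiently small fixed neighborhood of $0$. Then Assumptions 1 and 2 hold with $\mathsf B=V''(0)-c_0\,\mathrm{Id}$. The results therefore cover the restricted ensemble of every phonon stable multilattice, with no dominance of nearest neighbor interaction.

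## Appendix A. Log-concave Measures and a Multiplier Estimate

**Lemma A.1.** *Let $\nu\propto e^{-H}$ be a probability measure on a finite-dimensional Euclidean affine space, with $H''\ge\mathrm{Id}$. Let $\Psi$ be real with Lipschitz constant $L$.*

*(a) $\nu(e^{\Psi-\nu(\Psi)})\le e^{L^2/2}$ and $\mathrm{Var}_\nu\Psi\le L^2$.*

*(b) Let $\nu'\propto e^{-\Psi}\nu$. Then $\nu'(g)^q\le e^{C_sL^2}\nu(g^q)$ for all $g\ge0$ and $q\ge s>1$, where $C_s$ depends only on $s$.*

*(c) If $X,Y\ge0$ and $X(u)\le Y(u')e^{|u-u'|^2/6}$ for all $u,u'$, then $\nu(X^2)\le\nu(Y)^2$.*

*Proof.* Part (a) is the standard concentration inequality [6, 22].

For (b), let $\varrho=d\nu'/d\nu$, and let $q'\le s'$ be the conjugate exponents of $q$ and $s$. Hölder's inequality gives $\nu'(g)^q\le\nu(g^q)\,\nu(\varrho^{q'})^{q-1}$. Moreover,
$$\nu(\varrho^{q'})^{q-1}=\|\varrho\|_{L^{q'-1}(\nu')}\le\|\varrho\|_{L^{s'-1}(\nu')}=\nu(\varrho^{s'})^{s-1}.$$
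Jensen's inequality gives $\varrho\le e^{\nu(\Psi)-\Psi}$, and (a) applies.

For (c), we may assume $Y>0$. Uniform convexity and the hypothesis give
$$e^{-H(u/3+2u'/3)}\ge e^{-H(u)/3-2H(u')/3+|u-u'|^2/9}\ge\big(X^2e^{-H}\big)(u)^{1/3}\,\big(Y^{-1}e^{-H}\big)(u')^{2/3}.$$
The Prékopa–Leindler inequality and Jensen's inequality yield $\nu(X^2)\le\nu(Y^{-1})^{-2}\le\nu(Y)^2$. ∎

**Lemma A.2.** *Let $\mathsf A$ be any symmetric matrix such that $Q(v,v)\ge c\|Dv\|^2$ for all $N$ and all $v\in\mathcal U_0$. Define $\Gamma$ as in Section 4.1. Then, uniformly in $N\ge2$,*
$$\|\Gamma\xi\|_r\le C_r\|\xi\|_r\quad(1<r<\infty),\qquad \sum_{x\in\mathcal L}|x|^2|\Gamma(x)|^2\le C\log N .$$

*Proof.* For $0\ne k\in[-\pi,\pi]^d$ the symbol is $\hat\Gamma=\hat D(\hat D^*\mathsf A\hat D)^{-1}\hat D^*$. It does not depend on the coordinates used in the domain of $\hat D$. In the coordinates $w=|k|v_1$ and $\chi_\alpha=v_\alpha-v_1$,
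$$(\hat Dv)_{(r,\alpha)}=\frac{e^{ik\cdot r}-1}{|k|}\,w+e^{ik\cdot r}\chi_\alpha .$$
This matrix is uniformly injective, and its derivatives of order $j$ are $O(|k|^{-j})$. By coercivity, $|\partial^j\hat\Gamma(k)|\le C_j|k|^{-j}$.

The zero mode is bounded and acts by averaging. We treat it separately and cut off the symbol smoothly for $|k|\le1/N$. Mikhlin's theorem and transference [18, 19] then give the first estimate.

For the second, apply Plancherel's identity to differences of $\hat\Gamma$ on the dual grid. Since $d\ge2$,
$$\sum_x|x|^2|\Gamma(x)|^2\le CN^{-d}\sum_k\big(|k|+N^{-1}\big)^{-2}\le C\log N .\qquad∎$$

## References

[1] A. Abdulle, P. Lin, A. V. Shapeev, *A priori and a posteriori $W^{1,\infty}$ error analysis of a QC method for complex lattices*, arXiv:1210.2076.

[2] S. Adams, S. Buchholz, R. Kotecký, S. Müller, *Cauchy–Born rule from microscopic models with non-convex potentials*, Mem. Amer. Math. Soc., to appear; arXiv:1910.13564.

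[3] S. Armstrong, P. Dario, *Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models*, arXiv:2203.14926.

[4] M. Biskup, R. Kotecký, *Phase coexistence of gradient Gibbs states*, Probab. Theory Related Fields 139 (2007).

[5] X. Blanc, C. Le Bris, F. Legoll, C. Patz, *Finite-temperature coarse-graining of one-dimensional models: mathematical analysis and computational approaches*, J. Nonlinear Sci. 20 (2010).

[6] S. G. Bobkov, M. Ledoux, *From Brunn–Minkowski to Brascamp–Lieb and to logarithmic Sobolev inequalities*, Geom. Funct. Anal. 10 (2000).

[7] D. Brydges, G. Guadagni, P. K. Mitter, *Finite range decomposition of Gaussian processes*, J. Stat. Phys. 115 (2004).

[8] D. Brydges, H.-T. Yau, *Grad $\phi$ perturbations of massless Gaussian fields*, Comm. Math. Phys. 129 (1990).

[9] S. Buchholz, C. Cotar, F. Schweiger, *Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian free field*, arXiv:2608.14526.

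[10] S. Conti, G. Dolzmann, B. Kirchheim, S. Müller, *Sufficient conditions for the validity of the Cauchy–Born rule close to $SO(n)$*, J. Eur. Math. Soc. 8 (2006).

[11] C. Cotar, J.-D. Deuschel, S. Müller, *Strict convexity of the free energy for a class of non-convex gradient models*, Comm. Math. Phys. 286 (2009).

[12] J.-D. Deuschel, G. Giacomin, D. Ioffe, *Large deviations and concentration properties for $\nabla\phi$ interface models*, Probab. Theory Related Fields 117 (2000).

[13] J.-D. Deuschel, T. Nishikawa, Y. Vignaud, *Hydrodynamic limit for the Ginzburg–Landau $\nabla\phi$ interface model with non-convex potential*, arXiv:1703.06292.

[14] L. M. Dupuy, E. B. Tadmor, R. E. Miller, R. Phillips, *Finite-temperature quasicontinuum: molecular dynamics without all the atoms*, Phys. Rev. Lett. 95 (2005).

[15] W. E, P. Ming, *Cauchy–Born rule and the stability of crystalline solids: static problems*, Arch. Ration. Mech. Anal. 183 (2007).

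[16] G. Friesecke, F. Theil, *Validity and failure of the Cauchy–Born hypothesis in a two-dimensional mass-spring lattice*, J. Nonlinear Sci. 12 (2002).

[17] T. Funaki, H. Spohn, *Motion by mean curvature from the Ginzburg–Landau $\nabla\phi$ interface model*, Comm. Math. Phys. 185 (1997).

[18] L. Grafakos, *Classical Fourier Analysis*, Springer.

[19] K. de Leeuw, *On $L_p$ multipliers*, Ann. of Math. 81 (1965).

[20] S. Hilger, *Decay of covariance for gradient models with non-convex potential*, arXiv:2007.10869.

[21] R. Kotecký, S. Luckhaus, *Nonlinear elastic free energies and gradient Young–Gibbs measures*, Comm. Math. Phys. 326 (2014).

[22] M. Ledoux, *The Concentration of Measure Phenomenon*, Amer. Math. Soc., 2001.

[23] D. Olson, X. Li, C. Ortner, B. Van Koten, *Force-based atomistic/continuum blending for multilattices*, arXiv:1611.05935.

[24] C. Ortner, F. Theil, *Justification of the Cauchy–Born approximation of elastodynamics*, Arch. Ration. Mech. Anal. 207 (2013).

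[25] A. V. Shapeev, M. Luskin, *Accuracy of computation of crystalline defects at finite temperature*, arXiv:1409.5739.

[26] E. B. Tadmor, M. Ortiz, R. Phillips, *Quasicontinuum analysis of defects in solids*, Philos. Mag. A 73 (1996).

[27] E. B. Tadmor, G. S. Smith, N. Bernstein, E. Kaxiras, *Mixed finite element and atomistic formulation for complex crystals*, Phys. Rev. B 59 (1999).

[28] F.-Y. Wang, *Logarithmic Sobolev inequalities on noncompact Riemannian manifolds*, Probab. Theory Related Fields 109 (1997).

[29] J. Z. Yang, C. Mao, X. Li, C. Liu, *On the Cauchy–Born approximation at finite temperature*, arXiv:1310.2708.
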